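# Generating II₁ factors and their unitary groups from prescribed conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a II₁ factor with separable predual. We determine exactly when given subalgebras of $M$ have unitary conjugates that generate $M$, and when given unitaries have conjugates that generate a dense subgroup of $\mathcal U(M)$. In both cases the answer is one trace inequality with one exception, and the conjugating unitaries can be taken arbitrarily close to $1$ in operator norm. For example, $M$ is generated by three projections of trace $1/3$, and $\mathcal U(M)$ contains a dense copy of $\mathrm{PSL}_2(\mathbb Z)$.

## 1. Introduction

Throughout, $(M,\tau)$ is a II₁ factor with separable predual. Subalgebras are unital von Neumann subalgebras. Density of a subgroup of $\mathcal U(M)$ refers to the norm $\|x\|_2=\tau(x^*x)^{1/2}$.

### Previously known results

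Building on Shen [Sh], Dykema, Sinclair, Smith and White [DSSW] proved that $M$ is generated by $n+1$ self-adjoint elements if Shen's invariant satisfies $\mathcal G(M)<n/2$.

In 2026, OpenAI [OA] proved that every such $M$ is generated by two self-adjoint elements, and hence that $\mathcal G(M)=0$. This was deduced from a relative theorem: if $P\subset M$ is a II₁ subfactor with $P'\cap M=\mathbb C$, then the unitaries $u$ with $W^*(P,u)=M$ form a $\|\cdot\|_2$-dense $G_\delta$ set. These are the strongest general generation theorems known to me. They do not prescribe the conjugacy classes of the generators, and they concern the generated algebra rather than the generated group.

For prescribed subalgebras, the known results give factoriality. Dykema [Dy] determined when a free product of finite-dimensional or hyperfinite tracial algebras is a factor. Ioana, Spaas and Vigdorovich [ISV, Theorem E] showed that two subalgebras satisfying such a factoriality condition generate *some* II₁ factor after a $\|\cdot\|_2$-small unitary perturbation in a *larger* algebra.

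### New results

For a subalgebra $A\subset M$, put
$$m(A)=\sup\{\tau(z)/k^2:\ z\text{ a central projection of }A,\ Az\cong \mathbb M_k(\mathbb C)\},$$
with $\sup\emptyset=0$. A positive supremum is attained, and $m(A)<1$ if $A\ne\mathbb C$. For a normal element $a$, the number $m(a):=m(W^*(a))$ is the largest trace of an eigenprojection of $a$.

Call a tuple $(A_1,\dots,A_n)$, with $n\ge2$ and all $A_l\neq\mathbb C$, **admissible** if

- $\sum_{l=1}^n m(A_l)\le n-1$, and
- it is not the case that $n=2$ and $\dim A_1=\dim A_2=2$.

**Theorem A.** *Let $n\geq2$ and let $A_1,\dots,A_n\ne\mathbb C$ be subalgebras of $M$. For $u\in\mathcal U(M)^n$ put $N_u=\bigvee_l u_lA_lu_l^*$. The following are equivalent.*

1. *$(A_1,\dots,A_n)$ is admissible.*
2. *$N_u=M$ for some $u$.*
3. *$\{u:N_u=M\}$ is a $\|\cdot\|_2$-$G_\delta$ set that is dense in $\mathcal U(M)^n$ for the operator norm.*

**Theorem B.** *Let $n\ge 2$ and let $a_1,\dots,a_n\in\mathcal U(M)$ be non-scalar. Let $\Gamma_u$ be the $\|\cdot\|_2$-closure of the group generated by the $u_la_lu_l^*$. The following are equivalent.*

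1. *$\sum_l m(a_l)\le n-1$, and if $n=2$ then $a_1$ or $a_2$ has at least three points in its spectrum.*
2. *$\Gamma_u=\mathcal U(M)$ for some $u$.*
3. *$\{u:\Gamma_u=\mathcal U(M)\}$ is a $\|\cdot\|_2$-$G_\delta$ set that is dense in $\mathcal U(M)^n$ for the operator norm.*

The criterion in Theorem B is the analogue of Gerhardt's criterion [Ge] for Zariski-dense generation of special linear groups from conjugacy classes.

**Corollary C.**

1. *For $n\ge3$, $M$ is generated by projections of traces $t_1,\dots,t_n\in(0,1)$ if and only if $\sum_l\min(t_l,1-t_l)\ge1$.*
2. *For $k\ge2$ and $0<t\le 1/2$, $M$ is generated by a given unital copy of $\mathbb M_k(\mathbb C)$ and some projection of trace $t$ if and only if $t\ge k^{-2}$.*
3. *Given countably many non-scalar $x_j\in M$, there is one self-adjoint $b$ with $W^*(x_j,b)=M$ for all $j$. Given countably many non-scalar unitaries $a_j$, there is one unitary $b$ with $\langle a_j,b\rangle$ dense in $\mathcal U(M)$ for all $j$.*
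4. *Single generators are norm dense in $M$. Pairs generating a dense subgroup are norm dense in $\mathcal U(M)^2$.*
5. *For integers $p\ge2$ and $q\ge3$, $\mathcal U(M)$ has a dense subgroup isomorphic to $\mathbb Z/p*\mathbb Z/q$.*

Theorem A contains the generation theorem of [DSSW] and both theorems of [OA]. In the relative theorem, it replaces the irreducible subfactor by an arbitrary subalgebra $P\neq\mathbb C$, and $\|\cdot\|_2$-density by norm density. To see this, apply it to $(P,W^*(u))$ for the norm-dense set of unitaries $u$ without eigenvalues.

### Sources of the method

No result of [OA] is assumed, but Section 4 adapts its central idea: a coordinated perturbation along a long word, applied at a Baire continuity point.

Section 3 uses a version of Voiculescu's dual systems [V2] and is inspired by Dabrowski's proof [Da] that finite free Fisher information excludes property Γ. Free perturbations inside $M^\omega$ were used to obtain factoriality in [GKPT].

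## 2. Preliminaries

### Baire category

*Generic* means: on a comeager subset of $\mathcal U(M)^n$ for the operator norm, which is a complete metric.

The functions $\operatorname{dist}_2(x,N_u)$ and $\operatorname{dist}_2(x,\Gamma_u)$ are $1$-Lipschitz in $x$ and are infima of $\|\cdot\|_2$-continuous functions of $u$. So they are jointly upper semicontinuous. Letting $x$ run through countable dense sets gives two facts.

- The sets in Theorems A(3) and B(3) are $G_\delta$ for $\|\cdot\|_2$, hence also for the operator norm.
- For generic $u$, all the functions $\operatorname{dist}_2(x,N_\bullet)$ and $\operatorname{dist}_2(x,\Gamma_\bullet)$, $x\in M$, are norm continuous at $u$. This holds because the discontinuities of a semicontinuous function form a meager set. We call such $u$ a *continuity point*.

To *perturb* an algebra is to conjugate it by a unitary as close to $1$ in norm as we please. Our hypotheses are invariant under conjugating each $A_l$ separately. So in density arguments it suffices to find suitable $u$ near $(1,\dots,1)$. When the desired property is invariant under simultaneous conjugation, one of the algebras can be kept fixed.

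### Analyticity

Let $F(u)$ be a $*$-polynomial in $u_1,\dots,u_n$ with coefficients in $M$, or the trace of one. If $F$ is not identically zero, then $\{F\ne0\}$ is norm open and dense. Indeed, any two tuples are joined by a path $(e^{ith_l}u_l)_l$, along which $F$ is real-analytic.

**Lemma 2.1.** *Let $a,b\in M$ be non-scalar normal elements and let $f\ne0$ be a projection. Each of the following holds for an open dense set of unitaries $u$:*

1. *$fuau^*f\notin\mathbb Cf$, provided $a=a^*$;*
2. *$[uau^*,b]\ne0$;*
3. *$\tau(uau^*b)\ne0$.*

*Proof.* By analyticity, one $u$ suffices in each case.

(1) Take non-zero spectral projections $1_{(-\infty,\alpha]}(a)$ and $1_{[\beta,\infty)}(a)$ with $\alpha<\beta$. Choose $u$ carrying a small non-zero subprojection of each under $f$.

(2) Take non-trivial spectral projections $p$ of $a$ and $q$ of $b$. Small equivalent projections under $q$ and $1-q$ lie in a copy of $\mathbb M_2$. This copy contains orthogonal projections $e_\pm$ with $e_-qe_+\neq0$. Choose $u$ with $e_+\le upu^*\le1-e_-$. Then $upu^*$ does not commute with $q$.

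(3) If the trace vanished identically, differentiation would give $\tau(h[uau^*,b])=0$ for all $h$ and $u$, contradicting (2). ∎

### Free independence

Fix a free ultrafilter $\omega$ on $\mathbb N$. Unitaries in a tracial ultrapower lift to sequences of unitaries. Self-adjoint elements lift to self-adjoint sequences with the same norm bound. We use three published results.

**(F1)** (Popa [P2, Theorem 0.1(a)], applied repeatedly.) If $P\subset M$ is a II₁ subfactor with $P'\cap M=\mathbb C$, possibly $P=M$, then $P^\omega$ contains Haar unitaries $p_0,p_1,\dots$ such that $M,W^*(p_0),W^*(p_1),\dots$ are free in $M^\omega$.

**(F2)** (Popa [P1]; see also [IPP, Theorem 1.1].) If $D\subset M$ is diffuse and $Q$ is tracial, then $D'\cap(M*Q)\subset M$.

**(F3)** (Voiculescu [V1].) Free self-adjoint elements $x_j$ of trace zero satisfy $\|\sum x_j\|\le\max\|x_j\|+2(\sum\|x_j\|_2^2)^{1/2}$.

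We also use the standard fact that if a Haar unitary $p$ is free from $B$ and $a,b\in\mathcal U(B)$, then $apb$ is a Haar unitary free from $B$.

## 3. Small free perturbations generate a full factor

**Proposition 3.1.** *Let $(A_1,\dots,A_n)$ be admissible and let $\varepsilon>0$. There are non-scalar unitaries $v_l=e^{ih_l}\in M^\omega$, with $h_l=h_l^*$ and $\|h_l\|\le\varepsilon$, such that $M,W^*(v_1),\dots,W^*(v_n)$ are free and*
$$N=\bigvee_l v_lA_lv_l^*$$
*is a II₁ factor with $N'\cap N^\omega=\mathbb C$.*

*Proof.* By (F1) and Borel functional calculus, choose free $v_l$ of this form whose spectral measures have smooth densities on the circle. Put
$$Q_l=W^*(v_l),\qquad \widetilde M=M*Q_1*\dots*Q_n,\qquad B_l=v_lA_lv_l^*.$$

Let $c_l=\sum_z (\tau(z)/k_z^2)\,z$, where the sum runs over the central projections $z$ of $B_l$ with $B_lz\cong\mathbb M_{k_z}$. Since $c_l\le m(A_l)$, admissibility gives
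$$\Delta:=(n-1)1-\sum_lc_l\ge0,\qquad\text{and moreover}\quad\Delta\ne0. \tag{3.1}$$
Indeed, suppose $\Delta=0$. Then $c_l=m(A_l)1$ for all $l$, and $\sum_l m(A_l)=n-1$. If $c_l=m(A_l)1\neq0$, then $1=\sum_z\tau(z)=m(A_l)\dim A_l$. Thus every $m(A_l)\le1/2$. This forces $n=2$ and $\dim A_1=\dim A_2=2$, which is excluded.

Below, algebras act on $L^2$ by left multiplication, $\rho(x)$ is right multiplication by $x$, and $\theta$ is the projection onto $\mathbb C1$.

**Step 1: dual operators.** Fix $l$ and write $v=v_l$. On $L^2(Q_l)$ define
$$T\xi=\sum_{j\ge0}\langle\xi,v^j\rangle v^j .$$
This operator is bounded because the density of $v$ is bounded. The vector $t=T1$ lies in $Q_l$ because the Fourier coefficients of the density are summable. Since $vTv^*=T-\theta$, the operator $S^0=t-T$ satisfies
$$S^01=0,\qquad vS^0v^*=S^0+\theta .$$

Write $\widetilde M=R_l*Q_l$, where $R_l$ is generated by $M$ and the $Q_k$ with $k\ne l$. Let $K_l$ and $H_l$ be the closed spans of the reduced words for this decomposition that end in a letter from $R_l\ominus\mathbb C$ and $Q_l\ominus\mathbb C$, respectively. Then
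$$L^2(\widetilde M)=(\mathbb C1\oplus K_l)\otimes L^2(Q_l).$$
Put $\widetilde S_l=1\otimes S^0$. It vanishes on $\mathbb C1\oplus K_l=H_l^\perp$.

The algebra $R_l$ acts on the first tensor factor, so it commutes with $\widetilde S_l$. On $K_l\otimes L^2(Q_l)$, the unitary $v_l$ also acts on the first factor. On $\mathbb C1\otimes L^2(Q_l)$ it acts on the second. Hence $v_l\widetilde S_lv_l^*=\widetilde S_l+\theta$, and this operator commutes with $v_lR_lv_l^*\supset B_l$.

Let $S_l$ be the compression of $\widetilde S_l$ to $L^2(N)$. Then
$$S_l1=0,\qquad [S_l,B_k]=0\quad(k\ne l),\qquad [S_l+\theta,B_l]=0 .$$
So $\theta+\sum_lS_l$ commutes with $N$ and fixes $1$, and is therefore the identity. Put
$$X_l=\sum_{k\ne l}S_k=1-\theta-S_l .$$
Then $X_l$ commutes with $B_l$ and kills $1$, so it vanishes on $L^2(B_l)$. The operator $X_l+\theta$ commutes with $B_k$ for $k\neq l$. Finally,
$$\sum_lX_l=(n-1)(1-\theta). \tag{3.2}$$

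**Step 2: averaging over the atomic part.** Fix $l$, and split $B_l$ into its atomic and diffuse summands. The unitary group $G$ of the atomic summand is a product of groups $\mathcal U(k_z)$, and is $\|\cdot\|_2$-compact. Using its Haar measure, put
$$\Phi(Z)=\int_G\rho(w)Z\rho(w)^*\,dw .$$
If there is no atomic summand, read $w=0$.

Schur orthogonality gives $\Phi(\theta)=c_lE_{B_l}$. This is a positive operator commuting with $B_l$. It follows that $\Phi(X_l+\theta)$ commutes with $B_l$ as well as with the other $B_k$, hence with $N$. Its value at $1$ is $c_l$, because $X_l$ vanishes on $L^2(B_l)$. Thus
$$\Phi(X_l+\theta)=\rho(c_l),\qquad \Phi(X_l)=\rho(c_l)-c_lE_{B_l}. \tag{3.3}$$

**Step 3: averaging over the diffuse part.** Let $s$ be a unitary of the diffuse summand of $B_l$ whose non-zero powers have trace zero. If there is no diffuse summand, put $s=0$.

For $k\ne l$ we have $s\in R_k$, so
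$$\langle\eta s^i,\eta's^{j}\rangle=\langle\eta,\eta'\rangle\langle s^i,s^j\rangle\qquad(\eta,\eta'\in H_k).$$
The spaces $H_ks^i$, $i\ge1$, are therefore mutually orthogonal. The projection of $\xi (s^{i})^*$ onto $H_k$ has norm at most that of the projection of $\xi$ onto $H_ks^i$. Since $\widetilde S_k$ vanishes on $H_k^\perp$, we get
$$\sum_{i\ge1}\|S_k\rho(s^i)^*\xi\|_2^2\le\|\widetilde S_k\|^2\|\xi\|_2^2\qquad(\xi\in L^2(N)).$$
By Cauchy–Schwarz,
$$\Big\|\frac1J\sum_{i=1}^J\rho(s^i)X_l\rho(s^i)^*\Big\|\le J^{-1/2}\sum_{k\ne l}\|\widetilde S_k\| . \tag{3.4}$$

**Step 4: there are no central sequences.** Suppose $p\in N'\cap N^\omega$ is a non-trivial projection. Represent $y=p-\tau(p)$ by a bounded sequence $(y_j)$ in $N$, and put $\psi(Z)=\lim_\omega\langle Zy_j,y_j\rangle$.

For $a\in\mathcal U(B_l)$, since $X_l$ commutes with $a$,
$$\big|\langle\rho(a)X_l\rho(a)^*y_j,y_j\rangle-\langle X_ly_j,y_j\rangle\big|\le2\|X_l\|\,\|y_j\|_2\,\|[y_j,a^*]\|_2 .$$
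The right side tends to $0$ along $\omega$, uniformly for $a$ in any $\|\cdot\|_2$-compact set. Take $a=w+s^i$ and average over $w\in G$ and $1\le i\le J$. The mixed terms vanish because $\int_G w\,dw=0$. Hence
$$\psi(X_l)=\psi(\Phi(X_l))+\psi\Big(\frac1J\sum_{i=1}^J\rho(s^i)X_l\rho(s^i)^*\Big).$$
Let $J\to\infty$. By (3.3) and (3.4), $\psi(X_l)$ is real and at most $\tau(c_ly^2)$. Summing over $l$, and using (3.2) and $\tau(y)=0$, gives $\tau(\Delta y^2)\le0$.

But $y^2\ge\min(\tau(p),1-\tau(p))^2>0$, so this contradicts (3.1). Thus $N'\cap N^\omega=\mathbb C$. In particular $N$ is a factor.

Finally, suppose $d=\dim N<\infty$. Then each $\Phi$ preserves the operator trace on $L^2(N)$, so $\operatorname{Tr}(X_l+\theta)=d\,\tau(c_l)$ by (3.3). Summing and using (3.2) gives
$$(n-1)d+1=d\sum_l\tau(c_l)\le(n-1)d,$$
which is absurd. So $N$ is of type II₁. ∎

**Corollary 3.2.**

1. *If $(A_1,\dots,A_n)$ is admissible, then $N_u$ is a factor for generic $u$.*
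2. *If $n=2$ and $A_1,A_2$ are diffuse, then $N_u'\cap M=\mathbb C$ for generic $u$.*

*Proof.* Let $\Lambda$ be the abstract free product of countable dense subgroups $G_l\subset\mathcal U(A_l)$. Let $\pi_u$ be the representation of $\Lambda$ with $\pi_u(g)=u_lgu_l^*$ for $g\in G_l$. For $u$ and $x$ in any tracial algebra $\widetilde M\supset M$, the usual minimal-norm argument gives
$$\kappa(u,x):=\inf_\mu\Big\|\sum_g\mu(g)\pi_u(g)x\pi_u(g)^*-\tau(x)\Big\|_2=\|E_{N_u'\cap\widetilde M}(x)-\tau(x)\|_2 .$$
Here $\mu$ ranges over the finitely supported probability measures on $\Lambda$.

(1) The algebra $N_u$ is a factor if and only if $\kappa(u,\pi_u(g))=0$ for all $g\in\Lambda$. Fix $g$ and $\eta>0$. The set $\{u:\kappa(u,\pi_u(g))<\eta\}$ is open. For the tuple $v$ of Proposition 3.1, some $\mu$ witnesses this strict inequality. Lifting $v$ gives a point of the set within $\varepsilon$ of $(1,\dots,1)$. The same argument applies at every base point, so the set is dense. Baire's theorem finishes the proof.

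(2) The pair is admissible. Take $v$, $N$ and $\widetilde M$ as in Proposition 3.1. By (F2),
$$N'\cap\widetilde M\subset v_1Mv_1^*\cap v_2Mv_2^*\subset (M*Q_1)\cap(M*Q_2)=M .$$
For $x\in M$ of trace zero, $E_M(v_1xv_1^*)=|\tau(v_1)|^2x$, and $|\tau(v_1)|<1$. Hence $v_1Mv_1^*\cap M=\mathbb C$. So $\kappa(v,x)=0$ for all $x\in M$. Now argue as in (1), with $x$ in a countable dense subset of $M$. ∎

## 4. Relative generation inside a conjugacy class

This section adapts the perturbation of [OA] to conjugation and to the operator norm.

**Proposition 4.1.** *Let $P\subset M$ be a II₁ subfactor with $P'\cap M=\mathbb C$, and let $s\in\mathcal U(M)$ have trace zero. Then $W^*(P,usu^*)=M$ for generic $u\in\mathcal U(M)$.*

*Proof.* Let $u$ be a continuity point of all the functions $\operatorname{dist}_2(x,W^*(P,usu^*))$, and replace $s$ by $usu^*$. Let $x\in M$ be orthogonal to $W^*(P,s)$. We show that $x=0$.

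Fix $\eta>0$. By continuity there is $\delta>0$ such that
$$|\tau(x^*W')|\le\eta \tag{4.1}$$
whenever $h=h^*\in M$, $\|h\|\le\delta$, and $W'$ is a product of unitaries of $P$ and copies of $e^{ih}se^{-ih}$. By lifting, (4.1) also holds for $h\in M^\omega$ and unitaries of $P^\omega$.

Fix $V\in\mathcal U(M)$ and a large integer $k$. With $p_0,\dots,p_k$ from (F1), put
$$g_1=p_0,\qquad g_{j+1}=g_jsp_j,\qquad W=g_{k+1},\qquad B=W^*(M,W).$$
The $g_j$ are Haar unitaries, and $M,W^*(g_1),\dots,W^*(g_{k+1})$ are free. The unitary $VW^*$ is Haar, so $VW^*=e^{iy}$ with $y=y^*\in B$, $\tau(y)=0$ and $\|y\|\le\pi$. Define
$$h=\frac1k\sum_{m=1}^kg_m^*yg_m,\qquad s'=e^{ih}se^{-ih},\qquad W'=p_0s'p_1s'\cdots s'p_k .$$
Telescoping gives
$$W'=\Big(\prod_{j=1}^kg_js's^*g_j^*\Big)W=\Big(\prod_{j=1}^ke^{i(y/k+\xi_j)}e^{-i\zeta_j}\Big)W,$$
where
$$\xi_j=\frac1k\sum_{m\ne j}(g_jg_m^*)\,y\,(g_jg_m^*)^*,\qquad\zeta_j=\frac1k\sum_{m}(g_jsg_m^*)\,y\,(g_jsg_m^*)^* .$$

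Let $\Sigma$ consist of $1$, the $g_jg_m^*$ with $j\ne m$, and all $g_jsg_m^*$, where $1\le j,m\le k$. We claim that the algebras $\gamma B\gamma^*$, $\gamma\in\Sigma$, are free. For distinct $\gamma,\gamma'\in\Sigma$, the element $\gamma^*\gamma'$ has one of the forms
$$f_0,\qquad f_0s^{\pm1}f_1,\qquad f_0s^*f_1sf_2,$$
with each $f_i$ a non-trivial element of the free group $\langle g_1,\dots,g_k\rangle$. Since $\tau(s)=0$, an alternating product of centered elements of the $\gamma B\gamma^*$ is a reduced word in $B*W^*(g_1,\dots,g_k)$. It therefore has trace zero, which proves the claim.

Consequently $B,\xi_1,\zeta_1,\dots,\xi_k,\zeta_k$ are free, and $\|\xi_j\|_2^2,\|\zeta_j\|_2^2\le\pi^2/k$. By (F3), $\|\xi_j\|$ and $\|\zeta_j\|=\|h\|$ are at most $3\pi/\sqrt k$. Since $\|e^{i(a+b)}-e^{ia}e^{ib}\|\le\|a\|\|b\|$ for self-adjoint $a,b$, we obtain
$$\Big\|W'-\Big(\prod_{j=1}^ke^{iy/k}e^{i\xi_j}e^{-i\zeta_j}\Big)W\Big\|\le\frac{3\pi^2}{\sqrt k}.$$

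Each $e^{i\xi_j}$ and each $e^{-i\zeta_j}$ occurs once in this product, and is free from the algebra generated by $x$ and all the other factors. Under the trace it can thus be replaced by its own trace. As $e^{iy}W=V$,
$$\tau(x^*W')=\lambda_k\,\tau(x^*V)+O(k^{-1/2}),\qquad\lambda_k=\prod_{j=1}^k\tau(e^{i\xi_j})\tau(e^{-i\zeta_j}).$$
From $\cos t\ge1-t^2/2$ we get $|\lambda_k|\ge(1-\pi^2/(2k))^{2k}\to e^{-\pi^2}$.

For large $k$ we have $\|h\|\le\delta$, so (4.1) yields $|\tau(x^*V)|\le e^{\pi^2}\eta$. Since $\eta$ and $V$ were arbitrary, $x=0$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *If $D\subset M$ is diffuse and $B\ne\mathbb C$, then $D\vee vBv^*=M$ for unitaries $v$ arbitrarily close to $1$ in norm.*

*Proof.* We may assume $D$ is abelian, and we may perturb both algebras. Choose $k\ge3$ with $1/k\le1-m(B)$. Choose projections $f_1,\dots,f_k\in D$ of trace $1/k$ with sum $1$, and let $D_0$ be their span.

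The pair $(D_0,B)$ is admissible. By Corollary 3.2(1), after perturbing $B$ the algebra $F=D_0\vee B$ is a factor. So $F$ contains matrix units $e_{ij}$ with $e_{ii}=f_i$.

The algebras $D_i=e_{1i}De_{i1}$ are diffuse subalgebras of the II₁ factor $M_1=f_1Mf_1$. By Corollary 3.2(2), there is $v_2\in\mathcal U(M_1)$ near $f_1$ such that $P=D_1\vee v_2D_2v_2^*$ is an irreducible II₁ subfactor of $M_1$. The algebra $D_3$ contains a unitary of trace zero. So Proposition 4.1 gives $v_3\in\mathcal U(M_1)$ near $f_1$ with $P\vee v_3D_3v_3^*=M_1$.

Put $v_i=f_1$ for all other $i$, and $w=\sum_ie_{i1}v_ie_{1i}$. This unitary is near $1$ and commutes with $D_0$. Therefore $wDw^*\vee B$ contains $F$, and it contains $e_{1i}wDw^*e_{i1}=v_iD_iv_i^*$ for each $i$. It thus contains $M_1$ and the matrix units, and equals $M$. ∎

### (1) ⇒ (3)

We show that generically $N_u$ contains a corner of $M$. After relabelling, one of the following three cases holds. In each we choose a non-trivial projection $r\in A_1$.

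- **(a)** $n\ge3$. Let $r\in A_1$ and $p\in A_3$ be non-trivial projections.
- **(b)** $n=2$, and $A_1$ contains non-zero projections $p_1,p_2,p_3$ with sum $1$. Let $r=p_1+p_2$.
- **(c)** $n=2$, and $A_1\cong\mathbb M_2$, with matrix units $e_{ij}$. Let $r=e_{11}$.

Fix a non-trivial projection $q\in A_2$. With $r_u=u_1ru_1^*$ and $q_u=u_2qu_2^*$, put
$$b(u)=r_uq_u(1-r_u)q_ur_u .$$
By Lemma 2.1(2), $b(u)\ne0$ on an open dense set. The condition
$$b(u)Mb(u)\subset N_u \tag{5.1}$$
defines a $G_\delta$ set, by upper semicontinuity of $\operatorname{dist}_2(b(u)xb(u),N_u)$. We prove that this set is dense by successive perturbations, keeping the same names for the perturbed objects.

First arrange that $[r,q]\ne0$. Let $f\le r$ be the support of $rq(1-r)qr$, so that $f\neq0$. By the two-projection theorem [Ha], there is a projection $f'\le1-r$ equivalent to $f$ with the following properties. The projection $f+f'$ commutes with $q$, and $r$ and $q$ commute under $1-f-f'$. Moreover, under an identification $(f+f')M(f+f')=\mathbb M_2(fMf)$,
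$$q(f+f')=R(\varphi)\begin{pmatrix}1&0\\0&0\end{pmatrix}R(\varphi)^*,\qquad R(\varphi)=\begin{pmatrix}\cos\varphi&-\sin\varphi\\ \sin\varphi&\cos\varphi\end{pmatrix},$$
with $\varphi\in fMf$ and $0\le\varphi\le\pi/2$.

In a masa of $fMf$ containing $\varphi$, choose a self-adjoint $\varphi'$ that is norm close to $\varphi$, has spectrum in $(0,\pi/2)$, and has no eigenvalues. Conjugate $A_2$ by $R(\varphi'-\varphi)+(1-f-f')$. After this perturbation:

- $f$ is still the support of $rq(1-r)qr$;
- $D=W^*(fqf)$ is a diffuse subalgebra of $fMf$;
- $(1-r)q(1-r)\notin\mathbb C(1-r)$.

Next define a non-scalar self-adjoint element $d\in rMr$.

- In case (a), perturb $A_3$ by Lemma 2.1(1) so that $d=rpr$ is non-scalar.
- In case (b), let $d=p_1$.
- In case (c), let $d=e_{12}qe_{21}$.

For $v\in\mathcal U(rMr)$, conjugate $A_3$ in case (a), or $A_1$ in cases (b) and (c), by $v+(1-r)$. This leaves $r$ and $q$ unchanged, and the new generated algebra contains $vdv^*$. It also contains $f$ and $D$.

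By Lemma 2.1(1) in $rMr$, choose $v'$ near $r$ such that $d'=fv'dv'^*f\notin\mathbb Cf$. By Lemma 5.1 in $fMf$, choose $v_0$ near $f$ with $D\vee W^*(v_0d'v_0^*)=fMf$. For $v=(v_0+r-f)v'$ we have $fvdv^*f=v_0d'v_0^*$. So the resulting algebra contains $fMf$, and (5.1) holds. This proves density.

Combining this with Corollary 3.2(1), for generic $u$ the algebra $N_u$ is a factor, $b(u)\ne0$, and (5.1) holds. Then $N_u\supset fMf$, where $f\neq0$ now denotes the support of $b(u)$. Since $N_u$ is a finite factor, it contains finitely many partial isometries $w_j$ with $\sum_j w_jw_j^*=1$ and $w_j^*w_j\le f$. Every $x\in M$ then satisfies
$$x=\sum_{i,j}w_i(w_i^*xw_j)w_j^*\in N_u .$$
This proves (3). The implication (3) ⇒ (2) is trivial.

### (2) ⇒ (1)

We may assume that $\bigvee_l A_l=M$. Two projections generate an algebra of type I, so the exceptional case cannot occur.

Suppose $\sum_l m(A_l)>n-1$, that is, $\sum_l(1-m(A_l))<1$. Then every $m(A_l)$ is positive, and is attained at a summand $A_lz_l\cong\mathbb M_{k_l}$. An index with $k_l\ge2$ contributes at least $3/4$ to the last sum. So we may assume $k_l=1$ for $l\ge2$.

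Write $k=k_1$, let $e_{ij}$ be matrix units of $A_1z_1$, and put $q=\bigwedge_{l\ge2}z_l$. Then
$$\tau(1-q)\le\sum_{l\ge2}(1-m(A_l))<m(A_1)=\tau(e_{11})/k .$$
Hence the projection $e=\bigwedge_{j=1}^ke_{1j}(e_{jj}\wedge q)e_{j1}$ has trace at least $\tau(e_{11})-k\tau(1-q)>0$.

Choose a projection $f\le e$ with $f\neq0,e$. Then $\sum_je_{j1}fe_{1j}$ is a non-trivial projection commuting with $A_1$. It lies under $q$, so it also commutes with $A_2,\dots,A_n$. This contradicts factoriality of $M$. ∎

## 6. Proof of Theorem B

Condition (1) says that $(W^*(a_l))_l$ is admissible. So (3) ⇒ (2) ⇒ (1) follows from Theorem A. Assume (1) from now on.

For a tuple of unitaries $a$ and a tuple of self-adjoint elements $h$, put $g_l=a_1\cdots a_{l-1}$ and
$$W(a)=a_1\cdots a_n,\qquad W(a;h)=\prod_{l=1}^ne^{ih_l}a_le^{-ih_l},\qquad\partial h=\sum_{l=1}^ng_l(h_l-a_lh_la_l^*)g_l^* .$$
By Taylor's formula and Hölder's inequality, the remainder $\mathcal R=W(a;h)-(1+i\partial h)W(a)$ satisfies
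$$\|\mathcal R\|\le2\Big(\sum_l\|h_l\|\Big)^2,\qquad\|\mathcal R\|_1\le2\Big(\sum_l\|h_l\|_2\Big)^2 . \tag{6.1}$$
The $L^2$-adjoint of $\partial$ is given by $(\partial^*y)_l=g_l^*yg_l-g_{l+1}^*yg_{l+1}$. Hence
$$\partial^*y=0\iff y\text{ commutes with }a_1,\dots,a_n. \tag{6.2}$$

We shall use *traceless logarithms*. Every unitary in a masa $D$ of a II₁ factor equals $e^{ix}$ for some $x=x^*\in D$ with $\tau(x)=0$ and $\|x\|\le2\pi$. To see this, take a logarithm $x_0\in D$ with $0\le x_0\le2\pi$, and subtract $2\pi p$ for a projection $p\in D$ of trace $\tau(x_0)/2\pi$.

Call a unitary $W$ *rigid* if $\liminf_{k\to\infty}\|W^k-1\|_2=0$.

**Lemma 6.1.** *For generic $u$, the product $W_u=\prod_lu_la_lu_l^*$ is rigid.*

*Proof.* For unitaries, $\|U-1\|_2^2\le2\|U-1\|_1$. So it suffices to show that for all $\eta>0$ and $k_0$, the open set
$$O=\{u:\|W_u^k-1\|_1<2\eta\text{ for some }k>k_0\}$$
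is dense. Fix $\varepsilon>0$, and take $v$ and $N$ from Proposition 3.1. Put $\tilde a_l=v_la_lv_l^*$ and $W=W(\tilde a)$, and form $\partial$ using $\tilde a$.

*Claim.* There is $C$ such that every $x\in N_{\rm sa}$ with $\tau(x)=0$ and $\|x\|\le2\pi$ satisfies $\|x-\partial h\|_1<\eta$ for some $h\in N_{\rm sa}^n$ with $\sum_l\|h_l\|_2^2\le C^2$.

Otherwise, choose a counterexample $x_C$ for each $C\in\mathbb N$. The Hahn–Banach theorem in $L^1(N)_{\rm sa}$ gives $y_C\in N_{\rm sa}$ of norm one with
$$\tau(x_Cy_C)\ge C\|\partial^*y_C\|_2+\eta .$$
Then $\|\partial^*y_C\|_2\le2\pi/C$. By (6.2), the sequence $(y_C)$ defines an element of $N'\cap N^\omega=\mathbb C$. The $x_C$ are bounded and traceless, so $\lim_\omega\tau(x_Cy_C)=0$. This contradiction proves the claim.

For each $k$, let $x\in N$ be a traceless logarithm of $W^{-k}$ commuting with $W$. Then $(e^{ix/k}W)^k=1$. Take $h$ from the claim and truncate it:
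$$b_l=k^{-1}h_l\,1_{[-\varepsilon k,\varepsilon k]}(h_l).$$
These elements satisfy
$$\|b_l\|\le\varepsilon,\qquad\|b_l\|_2\le C/k,\qquad\|b_l-h_l/k\|_1\le C^2/(\varepsilon k^2).$$
By (6.1),
$$\|W(\tilde a;b)-e^{ix/k}W\|_1\le\eta/k+O(k^{-2}),$$
with an implied constant depending only on $n$, $C$ and $\varepsilon$. Telescoping gives $\|W(\tilde a;b)^k-1\|_1\le\eta+O(k^{-1})$.

Fix $k>k_0$ for which this is less than $2\eta$. Lifting the unitaries $e^{ib_l}v_l\in M^\omega$ gives a point of $O$ within $2\varepsilon$ of $(1,\dots,1)$. ∎

**Lemma 6.2.** *Let $u$ be a continuity point for $\Gamma_\bullet$. Suppose that the $u_la_lu_l^*$ generate $M$ and that $W=W_u$ is rigid. Then $\Gamma_u$ contains the unitary group of $Z=\{W\}'\cap M$.*

*Proof.* We may assume $u=(1,\dots,1)$. Fix $h\in M_{\rm sa}^n$ and put $y=E_Z(\partial h)$.

Let $\eta>0$. By the mean ergodic theorem for $\operatorname{Ad}W$, there is $b\in M_{\rm sa}$ with $\|\partial h-y-(b-WbW^*)\|_2<\eta$. Put
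$$V_k=e^{ib/k}e^{iy/k}We^{-ib/k}.$$
By (6.1), $\|W(a;h/k)-V_k\|_2\le\eta/k+O(k^{-2})$. Since $y$ commutes with $W$, we have $V_k^k=e^{ib/k}e^{iy}W^ke^{-ib/k}$. Telescoping, and then letting $\eta\to0$, shows that
$$\lim_{k\to\infty}\|W(a;h/k)^k-e^{iy}W^k\|_2=0 .$$

By rigidity, a subsequence of $W(a;h/k)^k$ converges to $e^{iy}$. The $k$-th term belongs to $\Gamma_{u^{(k)}}$, where $u^{(k)}=(e^{ih_l/k})_l$ tends to $u$ in norm. Continuity of $\operatorname{dist}_2(e^{iy},\Gamma_\bullet)$ at $u$ gives $e^{iy}\in\Gamma_u$.

The $a_l$ generate the factor $M$. By (6.2), the range of $\partial$ is therefore $\|\cdot\|_2$-dense in the traceless self-adjoint elements of $M$. Hence $e^{ix}\in\Gamma_u$ for every traceless $x\in Z_{\rm sa}$.

Finally, any unitary of $Z$ lies together with $W$ in a masa of $M$, and that masa is contained in $Z$. So it has a traceless logarithm in $Z$. ∎

**Lemma 6.3.** *Let $\Gamma\subset\mathcal U(M)$ be a $\|\cdot\|_2$-closed subgroup containing $\mathcal U(D)$ for a masa $D\subset M$. Put*
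$$\mathfrak g=\{x\in M_{\rm sa}:e^{itx}\in\Gamma\text{ for all }t\in\mathbb R\}.$$
*Then $L=\mathfrak g+i\mathfrak g$ is a von Neumann algebra normalized by $\Gamma$, and $\mathcal U(L)\subset\Gamma$.*

*Proof.* By the Lie product and commutator formulas, $L$ is a self-adjoint complex Lie algebra containing $D$. It is $\|\cdot\|_2$-closed in $M$, because $\|e^{ix}-e^{iy}\|_2\le\|x-y\|_2$ for self-adjoint $x,y$. All assertions follow once we show that $L$ is closed under products.

Let $p,q\in D$ be orthogonal projections and let $x\in L$. Then $L$ contains
$$-[p,[q,x]]=pxq+qxp\qquad\text{and}\qquad[p,pxq+qxp]=pxq-qxp .$$
So $pxq\in L$.

For a finite partition of unity $(p_i)$ in $D$, write $x^\circ=\sum_{i\ne j}p_ixp_j$. For $x,y\in L$,
$$(x^\circ y^\circ)^\circ=\sum_{i,j,k\text{ distinct}}[p_ixp_j,\ p_jyp_k]\in L .$$
Also $dx^\circ,x^\circ d\in L$ for every $d$ in the span of the $p_i$.

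Take a refining sequence of partitions generating $D$. Since $D$ is maximal abelian, $x^\circ\to x-E_D(x)$ boundedly in $\|\cdot\|_2$, for every $x\in M$. So if $x,y\in L\cap\ker E_D$, then $xy-E_D(xy)\in L$ and $Dx\cup xD\subset L$. As $L=D+(L\cap\ker E_D)$, it is an algebra. ∎

### Completion of the proof

If $n=2$, relabel so that $a_2$ has at least three spectral points. Then $a_2^2$ is non-scalar. Consider the following *test words*:

- if $n=2$, the words $a_1a_2$ and $a_1a_2^2$;
- if $n\ge3$, the words $a_ia_j$ and $a_ia_ja_k$ with distinct indices.

By Lemma 2.1(3) and analyticity, each test word has non-zero trace after a generic conjugation of the $a_l$. For $a_ia_ja_k$, first use Lemma 2.1(2) to make $a_j$ and $a_k$ non-commuting, so that $a_ja_k$ is non-scalar.

Apply Theorem A, and apply Lemma 6.1 to every ordering of the indices. It follows that a generic $u$ has the following properties, where we now write $a_l$ for $u_la_lu_l^*$:

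- $u$ is a continuity point for $\Gamma_\bullet$;
- the $a_l$ generate $M$;
- every product $W_\sigma=a_{\sigma(1)}\cdots a_{\sigma(n)}$, $\sigma\in S_n$, is rigid;
- every test word has non-zero trace.

By Lemma 6.2, $\Gamma_u$ contains $\mathcal U(\{W_\sigma\}'\cap M)$ for each $\sigma$. In particular it contains the unitary group of a masa. Let $L$ be the algebra given by Lemma 6.3. It contains each $\{W_\sigma\}'\cap M$, and so each $W_\sigma$.

Let $G$ be the group generated algebraically by the $a_l$. Then $G\cap L$ is a normal subgroup of $G$. Comparing two orderings that differ by a swap of the first two entries shows that $a_ia_ja_i^*a_j^*\in L$. Hence $G/(G\cap L)$ is abelian.

For $g\in G$, put $z=g^*E_L(g)$. If $\gamma\in G$, then $\gamma g\gamma^*=wg$ for some $w\in\mathcal U(L)$. Since $\gamma$ normalizes $L$,
$$\gamma z\gamma^*=(wg)^*E_L(wg)=z .$$
So $z$ commutes with $M$ and is a scalar, and $E_L(g)=zg$. If $\tau(g)\ne0$, taking traces gives $z=1$, so $g\in L$.

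Thus $L$ contains all test words. These generate $G$, so $L=M$. Therefore $\Gamma_u\supset\mathcal U(L)=\mathcal U(M)$. ∎

## 7. Proof of Corollary C

Parts (1) and (2) follow from Theorem A, since $m(p)=\max(\tau(p),1-\tau(p))$ for a projection $p$, and $m(\mathbb M_k)=k^{-2}$.

For (3), fix a self-adjoint element, respectively a unitary, $b_0$ without eigenvalues. Then $W^*(b_0)$ forms an admissible pair with every algebra other than $\mathbb C$. For each $j$, Theorem A or B shows that $b=vb_0v^*$ works for a norm-dense $G_\delta$ set of unitaries $v$. Intersect these sets.

For (4), elements without eigenvalues are norm dense in $M_{\rm sa}$ and in $\mathcal U(M)$. Apply Theorem A to real and imaginary parts, and Theorem B to pairs of unitaries.

For (5), take $a_1$ and $a_2$ uniformly distributed on the $p$-th and $q$-th roots of unity. Since $1/p+1/q\le1$ and $q\geq 3$, generic conjugates generate a dense subgroup. By (F1), $a_1$ and $a_2$ have free conjugates in $M^\omega$. There, every non-trivial word of $\mathbb Z/p*\mathbb Z/q$ has trace zero. So no such word equals $1$ for all conjugates in $M$. By analyticity and Baire's theorem, the representation of $\mathbb Z/p*\mathbb Z/q$ is generically faithful. ∎
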